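# Ballistic transport for lattice Schrödinger operators: o(1/|n|) potentials in every dimension and arbitrary potentials on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damanik and Zhao proved ballistic moment bounds for absolutely continuous states of $-\Delta+V$ on $\mathbb Z^d$ when $V(n)=o(|n|^{-1})$. We show that such operators have no singular continuous spectrum, in every dimension and even after a long-range potential is added. A state with the relevant finite moment is ballistic exactly when it lies outside the pure point subspace. For $d\le2$, and at energies $|E|>2d-4$ for all $d$, the rescaled moments converge and the asymptotic velocity exists. For $d=1$ we prove that absolutely continuous spectrum implies ballistic transport, without time averaging, for every real potential.

## 1. Introduction

Let $H=H_0+V$ on $\ell^2(\mathbb Z^d)$, where $V$ is real and $(H_0u)(n)=-\sum_{|m|=1}u(n+m)$. Let $X=(X_1,\dots,X_d)$ be the position operator. Write
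$$u_t=e^{-itH}u,\qquad \langle x\rangle=(1+|x|^2)^{1/2},\qquad \|u\|_r=\|\langle X\rangle^ru\|,\qquad \mathcal H^r=\{u:\|u\|_r<\infty\}.$$
We study the ballistic bounds
$$C^{-1}t^r\le\|u_t\|_r\le Ct^r\qquad(t\ge1).\tag{1}$$

### Previous results

Damanik and Zhao [DZ] proved (1) for all $r>0$ and all nonzero $u\in\mathcal H^r\cap\mathcal H_{\rm ac}$, assuming $V(n)=o(|n|^{-1})$. They point out two open questions.

*Is singular continuous spectrum possible under this assumption when $d\ge2$?* For $d=1$ it is not, by Remling [Re]. In higher dimensions, Boutet de Monvel and Sahbani [BS] excluded it under a stronger, Dini-type, short-range condition, and they also allow a long-range term. Their proof uses $C^{1,1}$ Mourre theory. The condition $o(|n|^{-1})$ gives only the regularity $C^{1,u}$. In that class Golénia and Mandich [GM] obtained propagation estimates and the Rajchman property, which do not exclude singular continuous spectrum. One-dimensional theorems of this kind need not extend to higher dimensions: Becker and Yang [BY] recently disproved Simon's multidimensional $L^2$ conjecture.

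*Does absolutely continuous spectrum always imply ballistic transport when $d=1$?* The time-averaged statement is the Guarneri–Combes–Last bound [La]. Without averaging, results are known for special classes, including periodic [DLY], certain limit-periodic [F, GS] and certain quasiperiodic [GK] operators. See also [DY] for wave operators for a class of Hilbert–Schmidt perturbations. The general statement is still described as an expectation in [BDFY].

### New results

We consider potentials $V=W+L$, with $W$ and $L$ real, such that for some $\beta>0$ and all $j$,
$$W(n)=o(|n|^{-1}),\qquad L(n)=O(|n|^{-\beta}),\qquad L(n+e_j)-L(n)=O(|n|^{-1-\beta}).\tag{H}$$
The case $L=0$ is the hypothesis of [DZ]. We say that $u$ *escapes linearly* if
$$\lim_{c\downarrow0}\ \limsup_{t\to\infty}\|1_{|X|\le ct}\,u_t\|=0 .$$

**Theorem A.** Let $d\ge1$ and $r>0$, and assume (H).

1. $H$ has no singular continuous spectrum.
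2. Every $u\perp\mathcal H_{\rm pp}$ escapes linearly. The bounds (1) hold for every $u\in\mathcal H^r\setminus\mathcal H_{\rm pp}$, while $\|u_t\|_r=o(t^r)$ for $u\in\mathcal H^r\cap\mathcal H_{\rm pp}$.
3. Let $\mathcal K=\mathcal H_{\rm pp}+\operatorname{Ran}1_{\{|E|>2d-4\}}(H)$, which is the whole space if $d\le2$. For $u\in\mathcal K\cap\mathcal H^r$, the limit $\lim_{t\to\infty}t^{-r}\|u_t\|_r$ exists. For $u\in\mathcal K\cap\mathcal H^1$, the vector $t^{-1}e^{itH}Xe^{-itH}u$ converges in norm. Both limits are nonzero exactly when $u\notin\mathcal H_{\rm pp}$.

In the terminology of [DMY], part 3 upgrades norm-growth ballistic transport to strong ballistic transport.

**Theorem B.** Let $d=1$ and let $V:\mathbb Z\to\mathbb R$ be arbitrary, possibly unbounded. Every $u\in\mathcal H_{\rm ac}$ escapes linearly. For every $r>0$, (1) holds for all $u\in\mathcal H^r$ with $P_{\rm ac}u\ne0$. If the spectral measure of $u$ is absolutely continuous with density at most $\Lambda$, then
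$$\limsup_{t\to\infty}\|1_{|X|\le ct}\,u_t\|^2\le16\,c\,\Lambda\qquad(c>0).\tag2$$

Embedded eigenvalues can occur under (H): Ganguly and Liu [GL] construct one at $E=0$ on $\mathbb Z^2$ with $V=O(|n|^{-2})$. We do not decide whether the limits in Theorem A(3) exist for $d\ge3$ and $|E|<2d-4$.

### Methods

Theorem B rests on the fact that a polynomial of degree $N$ has only $O(N)$ intervals of monotonicity.

For Theorem A, note that a free wave of energy $E$ has $X/t$ concentrated on an algebraic hypersurface $P_E=0$. We use a small power of $|P_E(X/t)|$ as a weight. It depends only on position, so it commutes with the rough potential $W$. Along each classical ray it is a power of a polynomial, so it satisfies a uniform Hardy-type estimate. This gives a minimal velocity bound with a power rate, which overcomes the small power loss in a Morawetz–Agmon type inequality.

The framework of positive commutators and propagation observables comes from Mourre and Sigal–Soffer; see [HSS]. That powers of polynomials are uniformly Muckenhoupt weights goes back to Ricci and Stein [RiS]. We prove what we need of both.

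Inner products are antilinear in the first entry. The positive constants $c,C$ may change from line to line.

## 2. General facts

In this section $V$ is any real potential.

**Lemma 1.** For $t\ge0$ and $R\ge16dt$,
$$\|1_{|X|>R}\,u_t\|\le\|1_{|X|>R/2}\,u\|+e^{-R/4}\|u\|.$$

*Proof.* The function $\varphi(n)=\min\{R/2,(|n|-R/2)_+\}$ is bounded and $1$-Lipschitz. Hence $\|e^\varphi He^{-\varphi}-H\|\le2d(e-1)\le4d$, and the Dyson series gives $\|e^\varphi e^{-itH}e^{-\varphi}\|\le e^{4dt}$. Therefore $\|1_{|X|>R}\,e^{-itH}1_{|X|\le R/2}\|\le e^{4dt-R/2}\le e^{-R/4}$. ∎

By the layer-cake formula, Lemma 1 gives
$$\||X|^r1_{|X|>16dt}\,u_t\|\le C\|u\|_r\qquad(t\ge1).\tag3$$
This proves the upper bound in (1). It also shows that if $u\in\mathcal H^r$, and $f\in C_c(\mathbb R^d)$ equals $|y|^r$ for $|y|\le16d$, then
$$t^{-r}\|u_t\|_r=\|f(X/t)u_t\|+o(1).\tag4$$

**Lemma 2.**

(a) The linearly escaping vectors form a closed subspace $\mathcal E$. If $u\in\mathcal H^r$ is not orthogonal to $\mathcal E$, then (1) holds.

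(b) If $u\in\mathcal H_{\rm pp}$ and $f\in C_c(\mathbb R^d)$, then $e^{itH}f(X/t)u_t\to f(0)u$. If also $u\in\mathcal H^r$, then $\|u_t\|_r=o(t^r)$.

*Proof.* (a) Closedness follows from unitarity. Take a unit vector $u'\in\mathcal E$ with $a=|\langle u',u\rangle|>0$. Then
$$a=|\langle u'_t,u_t\rangle|\le\|1_{|X|\le ct}u'_t\|\,\|u\|+\|1_{|X|>ct}u_t\|.$$
For small $c$ and all large $t$, the last term is thus at least $a/2$, so $\|u_t\|_r\ge(ct)^ra/2$. For bounded $t$, use $\|u_t\|_r\ge\|u\|$.

(b) The first claim holds for eigenvectors by dominated convergence, and extends by density. The second follows from (4). ∎

## 3. Proof of Theorem B

**An oscillatory integral.** Let $F\ge0$ be bounded and monotone on a bounded interval $J$. Each set $\{F>s\}$ is an interval. With $F^*$ the decreasing rearrangement of $F$, this gives
$$\Big|\int_Je^{-itE}F\,dE\Big|\le\int_0^\infty\min\{|\{F>s\}|,2/t\}\,ds=\int_0^{2/t}F^*\le(2/t)^{1/2}\|F\|_{L^2(J)}.\tag5$$

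**The half-line.** Consider the operator on $\ell^2(\{1,2,\dots\})$ with Dirichlet boundary condition. Let $d\mu=w\,dE+d\mu_{\rm s}$ be the spectral measure of the cyclic vector $\delta_1$. In the spectral representation $L^2(\mu)$, the vector $\delta_n$ is a real polynomial of degree $n-1$.

Let $u$ be absolutely continuous with spectral density at most $\Lambda$. It is represented by a function $f$ that vanishes $\mu_{\rm s}$-a.e. and satisfies $|f|^2w\le\Lambda$. Put $g=fw\in L^1(\mathbb R)$, so that $|g|^2\le\Lambda w$. Splitting a test vector into real and imaginary parts gives
$$\|1_{X\le N}\,u_t\|\le\sqrt2\,\sup_q\Big|\int e^{-itE}q\,g\,dE\Big|,\tag6$$
where $q$ ranges over the real polynomials of degree less than $N$ with $\int q^2d\mu\le1$.

Fix $\eta>0$, and let $q_M=\max\{-M,\min\{q,M\}\}$. We have $\int_{|q|>M}w\le M^{-2}$ and $|f|^2\in L^1(w\,dE)$. So we can choose $M$, independently of $q$ and $N$, such that
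$$\int|q-q_M|\,|g|\le\Big(\int_{|q|>M}|f|^2w\Big)^{1/2}\le\eta .$$

Next take finitely many disjoint bounded intervals $J_1,\dots,J_k$. Let $\tilde g,\tilde w$ equal the averages of $g,w$ on each $J_i$, and vanish elsewhere. Choose the intervals so that
$$M\|g-\tilde g\|_1\le\eta,\qquad M^2\|w-\tilde w\|_1\le\eta .$$
This choice is also independent of $q$ and $N$. By Cauchy–Schwarz, $|\tilde g|^2\le\Lambda\tilde w$. Hence
$$\|q_M\tilde g\|_{L^2}^2\le\Lambda\int q_M^2\tilde w\le\Lambda(1+\eta).$$

The sign changes of $q$ and $q'$ cut the $J_i$ into at most $k+2N$ intervals. On each of them, $q_M\tilde g$ is a constant times a nonnegative monotone function. Apply (5) on each interval and sum by Cauchy–Schwarz:
$$\Big|\int e^{-itE}q\,g\,dE\Big|\le2\eta+\Big(\frac{2(k+2N)\Lambda(1+\eta)}t\Big)^{1/2}.$$
Insert this in (6) with $N=\lfloor ct\rfloor+1$. Letting $t\to\infty$ and then $\eta\to0$, we obtain
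$$\limsup_{t\to\infty}\|1_{X\le ct+1}\,u_t\|^2\le8c\Lambda.\tag7$$

**The whole line.** Removing the bond between $0$ and $1$ gives a direct sum $H'$ of two half-line operators, and $H-H'$ has rank two. The Kato–Rosenblum theorem [RS, Theorem XI.8] states that the wave operators exist and are complete for self-adjoint operators with trace class difference. Thus $u'=\lim_{t\to\infty}e^{itH'}e^{-itH}u$ exists for $u\in\mathcal H_{\rm ac}(H)$. By intertwining, its spectral measure for $H'$ equals that of $u$ for $H$.

If this measure has density at most $\Lambda$, so do the spectral measures of both half-line components of $u'$. Since $u_t-e^{-itH'}u'\to0$, (7) gives (2).

Vectors with bounded spectral density are dense in $\mathcal H_{\rm ac}$. So $\mathcal H_{\rm ac}\subset\mathcal E$, and Lemma 2(a) completes the proof. ∎

## 4. A weighted inequality

From now on assume (H), with $\beta<1/2$ without loss of generality. Let $(S^mu)(n)=u(n+m)$; this shift has symbol $e^{im\cdot\theta}$. The operators $H_0$ and $p_j=i[H,X_j]=-i(S^{e_j}-S^{-e_j})$ have the symbols
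$$\varepsilon(\theta)=-2\sum_j\cos\theta_j,\qquad v_j(\theta)=2\sin\theta_j .$$
The critical values of $\varepsilon$ form the set $\mathcal Z=\{-2d,-2d+4,\dots,2d\}$. Call $E_0\in\mathbb R$ *regular* if it is neither in $\mathcal Z$ nor an eigenvalue of $H$. All but countably many energies are regular. Fix a regular $E_0$.

If $K$ is compact, then $\|K1_{(E_0-\epsilon,E_0+\epsilon)}(H)\|\to0$ as $\epsilon\to0$. So for every $\eta>0$,
$$\|K\varphi\|\le\eta\|\varphi\|+C_\eta\|(H-E_0)\varphi\|.\tag8$$
Write $\|p\varphi\|^2=\sum_j\|p_j\varphi\|^2$. Since $|v|^2+(\varepsilon-E_0)^2\ge c$ and $V$ is compact, (8) gives
$$\|p\varphi\|^2\ge c\|\varphi\|^2-C\|(H-E_0)\varphi\|^2.\tag9$$

**Lemma 3.** For each $\gamma\in(0,1)$ there are an open interval $I_\gamma\ni E_0$ and a constant $C$ such that, for all $E\in I_\gamma$ and all finitely supported $\phi$,
$$\|\langle X\rangle^{(\gamma-1)/2}\phi\|\le C\|\langle X\rangle^{(\gamma+1)/2}(H-E)\phi\|.$$

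*Proof.* Let $A=\frac12\sum_j(X_jp_j+p_jX_j)$. Then $A-X\cdot p$ is bounded and $i[H,A]=\sum_jp_j^2+K$. Here $K=i[V,A]$ is compact, because $V\to0$ and $V(n+e_j)-V(n)=o(|n|^{-1})$.

For $R\ge1$ put
$$\rho=(R^2+|X|^2)^{1/2},\qquad\varphi=\rho^{(\gamma-1)/2}\phi,\qquad f=\rho^{(\gamma-1)/2}(H-E)\phi .$$
The constants below do not depend on $R$ or $E$. Taylor's formula gives
$$\big(\rho(n\pm e_j)/\rho(n)\big)^{(1-\gamma)/2}=1\pm\tfrac{1-\gamma}2\,n_j\,\rho(n)^{-2}+O(\rho(n)^{-2}).$$
Therefore
$$f=(H-E)\varphi-i\tfrac{1-\gamma}2\rho^{-2}A\varphi+\rho^{-2}\mathcal R\varphi,\qquad\|\mathcal R\|\le C.\tag{10}$$
Pointwise Cauchy–Schwarz gives $\|\rho^{-1}A\varphi\|\le\|p\varphi\|+CR^{-1}\|\varphi\|$. Pairing (10) with $A\varphi$, we get
$$\begin{aligned}C\|\varphi\|\|\rho f\|\ge2\operatorname{Im}\langle A\varphi,f\rangle
&\ge\|p\varphi\|^2+\langle\varphi,K\varphi\rangle-(1-\gamma)\|\rho^{-1}A\varphi\|^2-CR^{-1}\|\varphi\|^2\\
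&\ge\gamma\|p\varphi\|^2-\|\varphi\|\|K\varphi\|-CR^{-1}\|\varphi\|^2 .\end{aligned}$$
By (8) and (9),
$$\|\varphi\|^2\le C\big(\|(H-E_0)\varphi\|^2+R^{-1}\|\varphi\|^2+\|\rho f\|^2\big).$$
By (10), $\|(H-E_0)\varphi\|\le\|\rho f\|+(|E-E_0|+C/R)\|\varphi\|$. Fixing $R$ large and taking $|E-E_0|$ small yields $\|\varphi\|\le C\|\rho f\|$. Since $\rho\asymp\langle X\rangle$ for this fixed $R$, the lemma follows. ∎

We record a consequence. If $E\in I_{1-2\beta}$, $0<\lambda\le1$ and $\|(H-E)\phi\|\le\lambda\|\phi\|$, then
$$\|\langle X\rangle^{-\beta}\phi\|\le C\lambda^\beta\|\phi\|.\tag{11}$$
Indeed, let $g\in C_c^\infty(\mathbb R^d)$ equal $1$ near $0$. Then $\|(H-E)g(\lambda X)\phi\|\le C\lambda\|\phi\|$, so Lemma 3 gives $\|\langle X\rangle^{-\beta}g(\lambda X)\phi\|\le C\lambda^{\beta-1}\lambda\|\phi\|$. The remainder $(1-g(\lambda X))\phi$ is supported where $\langle X\rangle^{-\beta}\le C\lambda^\beta$.

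## 5. The escape function

Define
$$P_E(y)=\prod_{\sigma\in\{\pm1\}^d}\Big(E-\sum_j\sigma_j\sqrt{4-y_j^2}\Big).$$
The product is even in each square root. It is therefore a real polynomial in $(E,y)$, of degree at most $D=2^d$ in $y$. Clearly
$$P_{\varepsilon(\theta)}(v(\theta))=0,\qquad\text{and}\qquad P_E(0)\ne0\ \text{ for }E\notin\mathcal Z.\tag{12}$$

Choose $r_0\in(0,1)$ and a bounded open interval $J_0\ni E_0$ such that $|P_E(y)|\ge c$ for $E\in J_0$ and $|y|\le4r_0$. If $|E_0|>2d-4$, also require $J_0\subset\{|E|>2d-4\}$. Fix a compact interval $J$ with $E_0$ in its interior, and $h_0\in(0,1)$, such that $J+[-h_0,h_0]\subset J_0$. Fix smooth compactly supported functions with values in $[0,1]$ as follows:

- $\zeta(y)$ equals $1$ for $|y|\le r_0$ and is supported in $|y|<2r_0$;
- $\omega(y)$ equals $1$ for $|y|\le18d$;
- $\kappa$ equals $1$ on $J+[-h_0,h_0]$ and is supported in $J_0$.

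The following objects depend on parameters $E\in J$ and $h\in(0,h_0]$. **All constants are uniform in $E$ and $h$.** Put $s=1/(4D)$. For $(y,\theta)\in\mathbb R^d\times\mathbb T^d$, set
$$y_\tau=v(\theta)+\tau(y-v(\theta)),\qquad Q(\tau)=P_E(y_\tau)^2+h^2,$$
$$w(y)=(P_E(y)^2+h^2)^s,\qquad M(y,\theta)=\Big(\int_0^1Q(\tau)\,d\tau\Big)^s,$$
$$\mathcal D=(v(\theta)-y)\cdot\nabla_y,\qquad\Omega=\{|y|\le17d,\ |\varepsilon(\theta)-E|\le h\}.$$
The vector field $\mathcal D$ generates the free motion of $y=x/t$ in logarithmic time. For smooth $a$,
$$\mathcal D[a(y_\tau,\theta)]=-\tau\,\partial_\tau[a(y_\tau,\theta)].\tag{13}$$
Call a family of smooth functions on $\mathbb R^d\times\mathbb T^d$ *tame* if, for each $k\ge0$, its derivatives of order $k$ are bounded by $C_kh^{-C_k}$.

**Lemma 4.** There are constants $N,c_*>0$ and real tame functions $\mathcal G,b_1,\dots,b_d$, supported in $\operatorname{supp}\omega\times\mathbb T^d$, such that
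$$\mathcal G=N\zeta(y)+\sum_jy_jb_j\tag{14}$$
everywhere, and on $\Omega$,
$$cM\le\mathcal G\le C,\qquad\mathcal D\mathcal G+c_*\Big(\mathcal G+w+\frac{|b|^2}w\Big)\le Ch^{2s}.\tag{15}$$

*Proof.* **Step 1: polynomial estimates.** The polynomial $Q$ is positive and has degree at most $2D$. Let $Q^*(\sigma)=\max_{[0,\sigma]}Q$. For $0<\sigma\le1$ we have, with constants depending only on $D$,
$$\frac1\sigma\int_0^\sigma Q\asymp Q^*(\sigma),\qquad Q^*(\sigma)\le Q(0)+C\sigma Q^*(1),\qquad\frac1\sigma\int_0^\sigma Q^{-s}\le CQ^*(\sigma)^{-s}.\tag{16}$$
The first two follow from scaling and the equivalence of norms on polynomials of bounded degree.

For the third, scale to $\sigma=1$. For a complex root $z$ of $Q$, let $\tau_z$ be the nearest point of $[0,1]$. For $\tau\in[0,1]$,
$$\frac{|\tau-z|}{\max_{\tau'\in[0,1]}|\tau'-z|}\ge\frac{|\tau-z|}{|\tau-z|+1}\ge\frac{|\tau-\tau_z|}2 .$$
So $Q(\tau)\ge cQ^*(1)\prod_z|\tau-\tau_z|$. Hölder's inequality now gives the claim, since $2Ds=1/2$.

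In particular $M(y_\tau,\theta)\asymp Q^*(\tau)^s$, while $w(y_\tau)=Q(\tau)^s$. With $F=M^2/w$, it follows that
$$w\le CM,\qquad M\le CF.\tag{17}$$

**Step 2: the main term.** On $\Omega$, (12) gives $Q(0)\le Ch^2$. Hence, by (16),
$$\int_{\sigma/2}^\sigma F(y_\tau,\theta)\frac{d\tau}\tau\le CQ^*(\sigma)^s\le C\big(\sigma^sM(y,\theta)+h^{2s}\big).$$
For $0<\alpha\le1$ define
$$G(y,\theta)=\int_0^1\tau^{\alpha-1}F(y_\tau,\theta)\,d\tau.$$
Summing over dyadic $\sigma$ gives $G\le C_1(M+h^{2s}/\alpha)$ on $\Omega$, with $C_1$ independent of $\alpha$. By (13) and integration by parts, $\mathcal DG=-F+\alpha G$. By (17), we can fix $\alpha$ so small that $\alpha C_1M\le F/2$. Then on $\Omega$,
$$\mathcal DG\le-\tfrac12F+C_1h^{2s},\qquad G\asymp M.\tag{18}$$
The upper bound on $G$ uses $M\ge h^{2s}$. For the lower bound, integrate over $[\frac12,1]$ and use (17) and $Q^*(\frac12)\asymp Q^*(1)$.

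**Step 3: correction near the origin.** If $\varepsilon(\theta)\in J_0$, then $|v(\theta)|>4r_0$ by (12). For such $\theta$, the function
$$B_0(y,\theta)=\int_0^1\zeta(y_\tau/2)\frac{d\tau}\tau$$
is therefore finite and smooth. It is positive for $|y|\le2r_0$, and $\mathcal DB_0=-\zeta(y/2)$ by (13). Put
$$B=1+\kappa(\varepsilon(\theta))\Big(\frac{B_0(y,\theta)}{B_0(0,\theta)}-1\Big).$$
This is smooth on $\mathbb R^d\times\mathbb T^d$, is independent of $E$ and $h$, and satisfies $B(0,\theta)=1$.

On $\Omega$ we have $B=B_0/B_0(0,\theta)$, so $\mathcal DB\le0$. Also $0\le B\le CM$ on $\Omega$. Indeed, if $B\ne0$, then $|y_\tau|\le4r_0$ for some $\tau\in[0,1]$, and so $M\ge c$. On $\Omega\cap\{|y|\le2r_0\}$ we have
$$B\ge c,\qquad\mathcal DB\le-c,\qquad w\asymp M\asymp F\asymp G\asymp1.\tag{19}$$

Define
$$\mathcal G=\omega\big((1-\zeta)G+NB\big),$$
$$b_j=\frac{y_j}{|y|^2}\,\omega(1-\zeta)(G+NB)+N\zeta\int_0^1(\partial_{y_j}B)(\tau y,\theta)\,d\tau .$$
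These functions satisfy (14). They are tame because $P_E^2+h^2\ge h^2$. On $\Omega$, (18) gives
$$\mathcal D\mathcal G\le-\tfrac12F+C_1h^{2s}+\big(\tfrac12\zeta F+G|\mathcal D\zeta|+N\mathcal DB\big).$$
By (19), the last bracket is nonpositive for a large fixed $N$. Moreover $\mathcal G\asymp M\le C$ and $|b|\le CM$ on $\Omega$. By (17), $\mathcal G+w+|b|^2/w\le CF$ there. This proves (15). ∎

**Lemma 5.** If $|E_0|>2d-4$, then $|y-v(\theta)|^2\le CM$ on $\Omega$.

*Proof.* Let $E\in J$ and $x\in[-2,2]^d$, and let $\xi$ be a unit vector. For large real $\tau$, the number $\sqrt{4-(x_j+\tau\xi_j)^2}$ is nonzero and purely imaginary if $\xi_j\ne0$. It lies in $[0,2]$ if $\xi_j=0$.

Suppose a factor of $P_E(x+\tau\xi)$ vanishes at such a $\tau$. Its imaginary part shows that at least two $\xi_j$ are nonzero. Its real part then gives $|E|\le2(d-2)$, a contradiction.

So the polynomial $\tau\mapsto P_E(x+\tau\xi)$ is nonzero. By compactness in $(E,x,\xi)$, one of its coefficients has modulus at least $c$. Hence $\tau\mapsto P_E(y_\tau)$ has a coefficient of modulus at least $c\min\{1,|y-v|\}^D$. This gives $M\ge c\min\{1,|y-v|\}^{1/2}$, which suffices because $|y-v|$ is bounded on $\Omega$. ∎

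## 6. Propagation estimates with a power rate

For $a(y,\theta)=\sum_ma_m(y)e^{im\cdot\theta}$ and $t\ge1$, define
$$\operatorname{Op}_t(a)=\sum_ma_m(X/t)S^m.$$
For tame $a,a'$, the following hold in operator norm:
$$\begin{gathered}
\operatorname{Op}_t(a)=O(h^{-C}),\qquad[X_j,\operatorname{Op}_t(a)]=O(h^{-C}),\\
\operatorname{Op}_t(a)\operatorname{Op}_t(a')=\operatorname{Op}_t(aa')+O(h^{-C}/t),\qquad\operatorname{Op}_t(a)^*=\operatorname{Op}_t(\bar a)+O(h^{-C}/t).
\end{gathered}\tag{20}$$
If $a$ is also supported in a fixed compact set, then
$$t\,\partial_t\operatorname{Op}_t(a)+it[H_0,\operatorname{Op}_t(a)]=\operatorname{Op}_t(\mathcal Da)+O(h^{-C}/t).\tag{21}$$
To verify these, note that $\sum_m\langle m\rangle^2\|a_m\|_{C^2}\le Ch^{-C}$. Then use $[S^m,X_j]=m_jS^m$ and $S^mg(X/t)=g((X+m)/t)S^m$. Apply Taylor's formula to first order for (20), and to second order for (21).

**Proposition 6.** Every regular $E_0$ lies in an open interval $I$ with the following property. Let $\psi=\chi(H)u$, where $\chi\in C_c^\infty(I)$ and $u$ is finitely supported.

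(a) There are $C$ and $\delta\in(0,1)$ such that $\|1_{|X|\le r_0|t|}\,\psi_t\|\le C|t|^{-\delta}$ for $|t|\ge1$.

(b) Suppose $|E_0|>2d-4$, and let $f\in C_c^\infty(\mathbb R^d;\mathbb R)$ be constant near $0$. There are $C,\delta>0$ such that $\|\operatorname{Op}_t(\mathcal Df)\psi_t\|\le Ct^{-\delta}$ for $t\ge1$.

*Proof.* The multiplication operators $K_j=X_jW$ are compact. Put $\eta=c_*/(2d)$, and let $C_\eta$ be such that (8) holds for every $K_j$. Choose $I\subset J\cap I_{1-2\beta}$ containing $E_0$, with $C_\eta|I|\le\eta$.

Let $a_0=\zeta$ in case (a), and $a_0=\mathcal Df$ in case (b). By (19) and Lemma 5, respectively,
$$a_0^2\le CM\quad\text{on }\Omega.\tag{22}$$
It suffices to prove $\|\operatorname{Op}_T(a_0)\psi_T\|\le CT^{-\delta}$ for large $T$. Negative times in (a) then follow by complex conjugation.

**Step 1: narrow energy windows.** Put $\lambda=T^{-1/4}$. Choose a real $\xi\in C_c^\infty((-1,1))$ with $\sum_{k\in\mathbb Z}\xi(x-k)^2=1$, and let $\chi_k(x)=\xi(x/\lambda-k)$. Only $O(1/\lambda)$ of the operators $\chi_k(H)$ are nonzero, and we consider only those $k$.

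For $g\in C_c^\infty(\mathbb R)$, and for $Y$ bounded or $Y=X_j$, Duhamel's formula gives
$$\|[Y,g(H)]\|\le C\|[Y,H]\|\int|\tau\hat g(\tau)|\,d\tau.\tag{23}$$
For $g=\chi_k$ the integral is $O(1/\lambda)$.

Fix $k$ with $\phi=\chi_k(H)\psi\ne0$, and put
$$E=k\lambda,\qquad\mathfrak m^2=\|\phi\|^2+\lambda.$$
For large $T$ we have $E\in I$. By (23), $\||X|\phi\|\le C/\lambda$. We use the objects of Section 5 with this $E$, and choose $h$ at the end.

Let $T^{3/4}\le t\le T$. Call a vector *negligible* if its norm is at most $Ch^{-C}T^{-c}\mathfrak m$. Call a scalar negligible if its modulus is at most $Ch^{-C}T^{-c}\mathfrak m^2$. Here $c,C$ must not depend on $h,T,t,k$. We write $\mathcal N$ for negligible scalars.

The following vectors are negligible:
$$(H-E)\phi_t,\quad\langle X\rangle^{-\beta}\phi_t,\quad V\phi_t,\quad(H_0-E)\phi_t,\quad1_{|X|>16dt}\,\phi_t.\tag{24}$$
The first has norm at most $\lambda\|\phi\|$. The second is bounded by (11), and the next two follow from these. By Lemma 1, the last has norm $O((\lambda t)^{-1})=O(T^{-1/2})$, while $\mathfrak m\ge T^{-1/8}$.

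**Step 2: positivity.** Write $\langle a\rangle_t=\operatorname{Re}\langle\phi_t,\operatorname{Op}_t(a)\phi_t\rangle$. We claim that for real tame $a$,
$$a\ge0\text{ on }\Omega\quad\Longrightarrow\quad\langle a\rangle_t\ge-h\mathfrak m^2+\mathcal N.\tag{25}$$
Let $\nu(y)\ge0$ be smooth, equal to $0$ for $|y|\le16d$ and to $1$ for $|y|\ge17d$. Then, everywhere,
$$a':=a+h+h^{-2}\|a\|_\infty\big((\varepsilon-E)^2+\nu\big)\ge h.$$
So $\sqrt{a'}$ is tame, and (20) gives $\langle a'\rangle_t=\|\operatorname{Op}_t(\sqrt{a'})\phi_t\|^2+\mathcal N$. By (24), $\langle(\varepsilon-E)^2+\nu\rangle_t$ is negligible. This proves (25).

**Step 3: the commutator with the potential.** Let $Y_j=\operatorname{Op}_t(b_j)$. By (14),
$$t[V,\operatorname{Op}_t(\mathcal G)]=\sum_j[V,X_jY_j]=\sum_j\big([K_j,Y_j]+[X_jL,Y_j]-[X_j,Y_j]V\big).$$
The last term, applied to $\phi_t$, is negligible by (20) and (24).

For the middle term, (H) shows that $\ell(n)=n_jL(n)$ has discrete gradient $O(\langle n\rangle^{-\beta})$. Hence
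$$|\ell(n)-\ell(n+m)|\le C\langle m\rangle^2\langle n+m\rangle^{-\beta}.$$
This gives $\|[X_jL,Y_j]\langle X\rangle^\beta\|\le Ch^{-C}$, so $[X_jL,Y_j]\phi_t$ is negligible by (24).

For the first term, let $z=(\omega^2P_E^2+h^2)^{s/2}$ and $Z=z(X/t)$. Both $z$ and $1/z$ are tame, and $z^2=w$ on $\Omega$. **Since $Z$ commutes with $K_j$,**
$$\langle\phi_t,[K_j,Y_j]\phi_t\rangle=\langle K_jZ\phi_t,Z^{-1}Y_j\phi_t\rangle-\langle Z^{-1}Y_j^*\phi_t,K_jZ\phi_t\rangle .$$
By (20), both $Z^{-1}Y_j\phi_t$ and $Z^{-1}Y_j^*\phi_t$ equal $\operatorname{Op}_t(b_j/z)\phi_t$ up to negligible vectors. By (8) and the choice of $I$,
$$\|K_jZ\phi_t\|\le2\eta\|Z\phi_t\|+C_\eta\|(H-E)Z\phi_t\|.$$
The vector $(H-E)Z\phi_t$ is negligible, by (24) and $\|[H,Z]\|\le Ch^{-C}/t$. Therefore
$$|\langle\phi_t,[K_j,Y_j]\phi_t\rangle|\le4\eta\|Z\phi_t\|\,\|\operatorname{Op}_t(b_j/z)\phi_t\|+\mathcal N\le2\eta\langle z^2+b_j^2/z^2\rangle_t+\mathcal N.$$

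**Step 4: decay in one window.** Combine (21) with Step 3, and then use (15) and (25):
$$\begin{aligned}t\frac d{dt}\langle\mathcal G\rangle_t&\le\Big\langle\mathcal D\mathcal G+2\eta\big(d\,z^2+|b|^2/z^2\big)\Big\rangle_t+\mathcal N\\&\le-c_*\langle\mathcal G\rangle_t+Ch^{2s}\mathfrak m^2+\mathcal N.\end{aligned}$$
By (15) and (25), we also have $\langle\mathcal G\rangle_t\le C\mathfrak m^2+\mathcal N$ at $t=T^{3/4}$. Integrating from $T^{3/4}$ to $T$ gives
$$\langle\mathcal G\rangle_T\le C(T^{-c_*/4}+h^{2s})\mathfrak m^2+\mathcal N.$$
By (15) and (22), $a_0^2\le C\mathcal G$ on $\Omega$. So (20) and (25) give
$$\|\operatorname{Op}_T(a_0)\phi_T\|^2\le C\big(T^{-c_*/4}+h^{2s}+h^{-C}T^{-c}\big)\mathfrak m^2 .$$
Take $h=T^{-\epsilon}$ with $\epsilon>0$ small. The right side is then at most $CT^{-2\delta}\mathfrak m^2$, for some $\delta\in(0,\frac12)$ independent of $k$ and $T$.

**Step 5: summing over windows.** Let $Y=\operatorname{Op}_T(a_0)$. Then $\|[Y,H]\|\le C/T$. In case (a) this is clear. In case (b) we have $Y=\nabla f(X/T)\cdot(p-X/T)$, and we also use that $\nabla f$ vanishes near $0$ and that $V(n+e_j)-V(n)=O(\langle n\rangle^{-1})$.

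The sum of $\mathfrak m^2$ over the windows is bounded. By (23) and Step 4,
$$\|Y\psi_T\|^2=\sum_k\|\chi_k(H)Y\psi_T\|^2\le2\sum_k\|Y\chi_k(H)\psi_T\|^2+C\lambda^{-3}T^{-2}\le CT^{-2\delta}.\qquad∎$$

## 7. Proof of Theorem A

**Part 1.** Let $u$ be finitely supported, with spectral measure $\mu_u$, and let $E_0$ be regular. Take $I$ from Proposition 6 and $\chi\in C_c^\infty(I)$ equal to $1$ near $E_0$. Let $\psi=\chi(H)u$, and let $\delta$ be given by Proposition 6(a).

Choose a partition of unity $1=g_0(t)+\sum_{T=1,2,4,\dots}g(t/T)$, with $g_0,g\in C_c^\infty(\mathbb R)$ and $g$ supported in $1\le|t|\le4$. The Fourier transform of $\chi\mu_u$ is $\langle u,\psi_t\rangle$. So, as a distribution, $\chi\mu_u$ is a smooth function plus $\sum_T\nu_T$, where
$$\nu_T(E)=\frac1{2\pi}\int e^{itE}g(t/T)\langle u,\psi_t\rangle\,dt.$$
Put $\zeta_T=\zeta(4X/T)$. For large $T$ we have $\nu_T(E)=\langle u,\Phi_T(E)\rangle$, where
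$$\Phi_T(E)=\frac1{2\pi}\int e^{itE}g(t/T)\,\zeta_T\psi_t\,dt$$
is finitely supported. Integration by parts gives
$$(H-E)\Phi_T(E)=\frac1{2\pi}\int e^{itE}\Big(g(t/T)[H,\zeta_T]-\frac iTg'(t/T)\zeta_T\Big)\psi_t\,dt .$$
For large $T$, the integrand is supported in $|n|\le r_0T$ and $T\le|t|\le4T$. By Proposition 6(a), its norm is at most
$$CT^{-1}\|1_{|X|\le r_0T}\psi_t\|\le CT^{-1-\delta}.$$
Apply Lemma 3 with $\gamma=\delta$, and then Plancherel's theorem:
$$\int_{I_\delta}|\nu_T|^2\,dE\le CT^{1+\delta}\int_{\mathbb R}\|(H-E)\Phi_T(E)\|^2\,dE\le CT^{1+\delta}\cdot T\cdot T^{-2-2\delta}=CT^{-\delta}.$$
Thus the dyadic series $\sum_T\nu_T$ converges in $L^2(I_\delta)$, and $\mu_u$ is absolutely continuous near $E_0$.

Countably many such neighbourhoods cover the regular energies. The singular part of $\mu_u$ is therefore carried by a countable set, so $u\perp\mathcal H_{\rm sc}$. Finitely supported vectors are dense, and hence $\mathcal H_{\rm sc}=\{0\}$.

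**Part 2.** For each regular $E_0$, the vectors $\psi$ of Proposition 6 span a dense subspace of $\operatorname{Ran}1_I(H)$. They escape linearly by Proposition 6(a). The intervals $I$ cover all but countably many energies, and $\mathcal E$ is closed. So $\mathcal H_{\rm pp}^\perp\subset\mathcal E$, and Lemma 2 gives the remaining claims.

**Part 3.** Let $\psi$ and $f$ be as in Proposition 6(b). Since $V$ commutes with $f(X/t)$, (21) gives
$$\frac d{dt}\,e^{itH}f(X/t)\psi_t=\frac1te^{itH}\operatorname{Op}_t(\mathcal Df)\psi_t+O(t^{-2}).$$
By Proposition 6(b), this is integrable on $[1,\infty)$. So $e^{itH}f(X/t)\psi_t$ converges.

The closed span of these $\psi$ and $\mathcal H_{\rm pp}$ contains $\mathcal K$, and the admissible $f$ are uniformly dense in $C_c(\mathbb R^d;\mathbb R)$. With Lemma 2(b), this shows that
$$\lim_{t\to\infty}e^{itH}f(X/t)u_t\quad\text{exists for all }u\in\mathcal K\text{ and }f\in C_c(\mathbb R^d;\mathbb R).$$
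By (4), $t^{-r}\|u_t\|_r$ converges for $u\in\mathcal K\cap\mathcal H^r$.

For $u\in\mathcal K\cap\mathcal H^1$, choose $f$ with $f(y)=y_j$ for $|y|\le16d$. By (3), $t^{-1}X_ju_t-f(X/t)u_t\to0$. Hence $t^{-1}e^{itH}Xe^{-itH}u$ converges, and the norm of its limit is $\lim t^{-1}\|u_t\|_1$. By Part 2, these limits vanish exactly when $u\in\mathcal H_{\rm pp}$. ∎
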